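\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\FF{\mathbb{F}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\dv{\operatorname{div}}
\def\Res{\operatorname{Res}}
\def\Tr{\operatorname{Tr}}

\begin{document}
\title[Strongly explicit codes]{Strongly explicit codes on the Tsfasman--Vl\u adu\c t--Zink~bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct linear codes on the Tsfasman--Vl\u adu\c t--Zink bound whose generator matrices can be computed entry by entry, in time polynomial in the logarithm of the length.
\end{abstract}
\maketitle

Tsfasman, Vl\u adu\c t, and Zink~\cite{TVZ} proved that over a field with $q=\ell^2$ elements there are arbitrarily long linear codes whose rate $R$ and relative distance $\delta$ satisfy
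\[
R+\delta\ \ge\ 1-\frac1{\ell-1}-o(1)\,.
\]
For $q\ge49$ this exceeds the Gilbert--Varshamov bound on an interval of rates. Garcia and Stichtenoth~\cite{GS} gave equations for suitable curves, but a generator matrix also requires a basis of a Riemann--Roch space, and the known methods find one by cancelling poles with linear algebra~\cite{NOQ,Shum}. For length $N$ the algorithm of~\cite{Shum} takes $O(N^3\log^3N)$ operations, and recent applications still rely on it~\cite{CDG,GRSZ}. Narayanan and Weidner~\cite{NW} reduce the precomputation to $O(N^{3/r}\log^3N)$ operations, at the price of multiplying the gap $1/(\ell-1)$ by about~$r$. Couveignes and Gasnier~\cite{CG} use abelian covers to describe certain codes above the Gilbert--Varshamov bound compactly. Chao, Cen, Ma, and Wang~\cite[Proposition~C.5]{CCMW} describe, entry by entry, a linear system whose solution space is a Riemann--Roch space.

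A family of codes is \emph{strongly explicit} if any prescribed entry of a generator matrix can be computed deterministically, without precomputation, in time $(\log N)^{O(1)}$. We have not found in the literature a strongly explicit family that reaches the Tsfasman--Vl\u adu\c t--Zink bound, or even one that exceeds the Gilbert--Varshamov bound. We give one that reaches it, over every finite field of square order and at every rate $R\ge1/(\ell-1)$. At smaller rates we do not obtain such generator matrices, but at all rates we obtain parity-check matrices with the same property.

The idea comes from the algorithm of Singh and Swanson~\cite{SS} for the integral closure, which builds on that of Leonard and Pellikaan~\cite{LP}. It starts from an easily described module that is too large, and $e$ applications of the Frobenius map divide the excess along each valuation by $p^e$. There, one continues until the excess disappears. We use the dual operator of Cartier, and stop when the total excess is $o(N)$. This happens as soon as $p^e$ is large compared with $\log N$, and then each entry depends only on a short power series at a single point.

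\section{The construction}

Let $\ell$ be a power of a prime $p$, let $q=\ell^2$, and let $k=\FF_q$. Put
\[
h(x)=x^\ell+x\,,\qquad\rho(x)=\frac{x^{\ell+1}}{h(x)}=\frac{x^\ell}{x^{\ell-1}+1}\,.
\]
On $k$, the polynomials $h(x)$ and $x^{\ell+1}$ are the trace and the norm to $\FF_\ell$. Hence the set $\Lambda$ of roots of $h$ is an $\ell$-element subgroup of $k$, and $\rho$ maps $\Gamma=k\setminus\Lambda$ into~$\FF_\ell^\times$.

Fix $n\ge1$. A \emph{point} is a sequence $P=(\alpha_0,\dots,\alpha_n)$ in $\Gamma$ with $h(\alpha_i)=\rho(\alpha_{i-1})$ for $1\le i\le n$. Choose $\xi\in k$ with $h(\xi)=1$. Each point arises from a unique \emph{label} $(\alpha_0,\lambda_1,\dots,\lambda_n)\in\Gamma\times\Lambda^n$ by the rule $\alpha_i=\xi\rho(\alpha_{i-1})+\lambda_i$, so there are
\[
N=(\ell^2-\ell)\,\ell^n
\]
points. We order them lexicographically by label. Since $h'=1$, a point determines unique power series $x_i\in\alpha_i+t\,k[[t]]$ with
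\[
x_0=\alpha_0+t\,,\qquad h(x_i)=\rho(x_{i-1})\quad\text{ for }1\le i\le n\,.
\]
We write $[t^j]_Pf$ for the coefficient of $t^j$ when these series are substituted into a rational expression $f$. For $a\in\{0,\dots,\ell-1\}^n$, we abbreviate $x_1^{a_1}\cdots x_n^{a_n}$ to $x^a$.

\begin{theorem}
\label{thm:main}
Let $Q=p^e$, let $\ell^{n+1}\le K\le N$, and let $J$ be the set of the first $K-\ell^{n+1}$ points. Consider the $K$ functions
\begin{align}
&\frac{x^a}{x_0-\beta}&&\text{for $\beta\in\Lambda$ and $a\in\{0,\dots,\ell-1\}^n$},\label{eqn:first}\\
&\frac1{x_0-\alpha_0}\prod_{i=1}^n\big(1+(x_i-\alpha_i)^{\ell-1}\big)&&\text{for $(\alpha_0,\dots,\alpha_n)\in J$}.\label{eqn:second}
\end{align}
Let $\bG$ be the $K\times N$ matrix whose entry in row $f$ and column $P$ is
\[
[t^{Q-1}]_Pf\quad\text{ if }P\notin J\,,\qquad\qquad[t^{-1}]_Pf\quad\text{ if }P\in J\,.
\]
\begin{enumerate}
\item Every nontrivial linear combination of the rows of $\bG$ has at least
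\[
d^*=N-K+1-g-\left\lfloor\frac{nN}{\ell Q}\right\rfloor
\]
nonzero entries, where $g<N/(\ell-1)$ is the genus of the field $F_n$ of Remark~\ref{rem:tower}.

\item Any entry of $\bG$ can be computed with $O(nQ^2\log\ell)$ operations in $k$, storing $O(Q)$ elements of $k$ besides the row and column indices. The implied constants are absolute.

\item Fix $q$, and fix $R$ with $1/(\ell-1)\le R<1-1/(\ell-1)$. For all large $n$ there is a code of length $N$, of rate at least $R$, and of relative distance at least
\[
1-R-\frac1{\ell-1}-\frac1n\,,
\]
with a generator matrix each entry of which takes $O(\log^5N)$ operations. If $1/n$ is replaced by a fixed $\varepsilon>0$, then $O(\log^3N)$ operations and $O(\log N)$ bits of memory suffice.
\end{enumerate}
\end{theorem}

The functions above have far too many poles to define a good code by evaluation. Extracting the coefficient of $t^{Q-1}$ removes almost all of these poles. The next two remarks collect what is needed to see this.

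\begin{remark}
\label{rem:tower}
Set $F_0=k(x_0)$ and $F_i=F_{i-1}(x_i)$, where $h(x_i)=\rho(x_{i-1})$. We use the following results of Garcia and Stichtenoth, \cite[Section~3]{GS}; see also \cite[Section~7.4]{Stichtenoth}. Each extension $F_i/F_{i-1}$ has degree $\ell$, the constant field of $F_n$ is $k$, and a place of $F_n$ with ramification index $r$ over $F_0$ has different exponent $2(r-1)$.

Thus the monomials $x^a$ are a basis of $F_n$ over $F_0$. The series attached to a point embed $F_n$ in $k((t))$, and so define a place of degree one with uniformizer $t=x_0-\alpha_0$. We identify the point with this place. The $\ell^n$ points with a given $\alpha_0$ are all the zeros of $x_0-\alpha_0$.

Let $S$ be the sum of the places of $F_n$ at which $x_0$ takes a value in $\Lambda\cup\{\infty\}$, each counted once. At any other place, induction on $i$ shows that $\rho(x_{i-1})$ is a unit, and that $x_i$ is finite with value outside $\Lambda$. Since $h'=1$, such a place is unramified over $F_0$. The Hurwitz formula now reads
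\[
2g-2=-2\ell^n+2(\ell+1)\ell^n-2\deg S\,,
\]
that is,
\begin{equation}
\label{eqn:genus}
g-1+\deg S=\ell^{n+1}\,.
\end{equation}
As $\deg S\ge\ell+1$, we get $g<\ell^{n+1}=N/(\ell-1)$.

Write $(f)_\infty$ for the divisor of poles of $f$ in $F_n$, and set
\[
\Delta=(\ell-1)\sum_{i=1}^n(x_i)_\infty\,.
\]
The support of $\Delta$ is contained in that of $S$, and $(f)_\infty\le\Delta$ for every nonzero $k$-linear combination $f$ of the $x^a$. The rational functions $h$ and $\rho$ both have degree~$\ell$, so $\deg(x_i)_\infty=\deg(x_{i-1})_\infty$ for each $i$. All these degrees therefore equal $\ell^n$, and
\begin{equation}
\label{eqn:delta}
\deg\Delta=(\ell-1)\,n\,\ell^n=nN/\ell\,.
\end{equation}
\end{remark}

\begin{remark}
\label{rem:cartier}
Let $\Omega_i=F_i\,dx_0$ be the space of differentials of $F_i$. The Cartier operator is the additive map on $\Omega_n$ given by
\[
C\big((u_0^p+u_1^px_0+\dots+u_{p-1}^px_0^{p-1})\,dx_0\big)=u_{p-1}\,dx_0\,.
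\]
It preserves each $\Omega_i$, and satisfies $C(u^p\omega)=u\,C(\omega)$ and $C(du/u)=du/u$. It does not depend on the separating variable $x_0$; see \cite{Serre} or \cite{Couvreur}. Consequently, if $t$ is a uniformizer at any place, then
\begin{equation}
\label{eqn:local}
C^e\Big(\sum_jc_jt^j\,\frac{dt}t\Big)=\sum_jc_{jQ}^{1/Q}\,t^j\,\frac{dt}t\qquad\text{ for }Q=p^e\,.
\end{equation}
If $v$ is the valuation at that place and $m$ is an integer, it follows that
\begin{equation}
\label{eqn:divide}
v(\omega)\ge-1-m\qquad\text{ implies }\qquad v(C^e\omega)\ge-1-\lfloor m/Q\rfloor\,.
\end{equation}
The case $m=-1$ says that $C$ creates no new poles. Estimate~\eqref{eqn:divide} is the counterpart, for differentials, of the valuation estimate in the proof of \cite[Theorem~1.1]{SS}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Let $f$ be a nontrivial $k$-linear combination of the functions \eqref{eqn:first} and~\eqref{eqn:second}. The entries of $\bG$ are linear in the row function, so the corresponding combination of rows has entries $[t^{Q-1}]_Pf$ for $P\notin J$ and $[t^{-1}]_Pf$ for $P\in J$. Set
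\[
\omega=f\,dx_0\qquad\text{and}\qquad\theta=C^e(\omega)\,.
\]
We bound the poles of $\theta$, show that $\theta\neq0$, and then count its zeros. We regard $J$ also as a reduced divisor.

For $\gamma\in k$, the logarithmic differential $dx_0/(x_0-\gamma)$ has at most simple poles, and these lie among the zeros and poles of $x_0-\gamma$. Hence a function~\eqref{eqn:first}, multiplied by $dx_0$, has poles bounded by $S+\Delta$.

Next consider the function~\eqref{eqn:second} attached to $P=(\alpha_0,\dots,\alpha_n)$. The product in it takes the value $1$ at $P$. If $P'=(\alpha_0,\alpha_1',\dots,\alpha_n')$ is another point with the same first coordinate, let $i$ be least with $\alpha_i'\neq\alpha_i$. Then $\alpha_i'-\alpha_i$ is a nonzero root of~$h$, so $1+(\alpha_i'-\alpha_i)^{\ell-1}=0$, and the product vanishes at $P'$. Thus this function, multiplied by $dx_0$, has poles bounded by $S+\Delta+P$, and has residue $1$ at~$P$.

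It follows that the poles of $\omega$ are bounded by $S+J+\Delta$. By~\eqref{eqn:divide}, those of $\theta$ are bounded by
\[
E=S+J+\lfloor\Delta/Q\rfloor\,,
\]
where the floor is taken coefficient by coefficient.

We now prove that $\theta\neq0$. If the function attached to some $P\in J$ occurs in $f$ with a nonzero coefficient, then that coefficient is $\Res_P\omega$. By~\eqref{eqn:local}, the residue of $\theta$ at $P$ is its $Q$-th root, and we are done. Otherwise
\[
\omega=\sum_ax^aw_a\,,
\]
where the $w_a$ are $k$-linear combinations of the differentials $dx_0/(x_0-\beta)$ with $\beta\in\Lambda$, and are not all zero. Let $\kappa=C^{\log_pq}$. This operator is $k$-linear, satisfies $\kappa(u^q\eta)=u\,\kappa(\eta)$, and fixes each $w_a$. It suffices to show that $\kappa^j(\omega)\neq0$ for all $j$, since $\kappa^j(\omega)$ is the image of $\theta$ under a power of $C$ when $j$ is large.

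Raising $x_i^\ell=\rho(x_{i-1})-x_i$ to the power $\ell$ gives
\[
x_i=x_i^q+r_i\,,\qquad\text{ where }r_i=\rho(x_{i-1})-\rho(x_{i-1})^\ell\in F_{i-1}\,.
\]
For $\eta\in\Omega_{i-1}$ and $0\le m<\ell$, the binomial theorem therefore yields
\[
\kappa(x_i^m\eta)=\sum_{j=0}^m\binom mj\,x_i^j\,\kappa(r_i^{m-j}\eta)\ \in\ x_i^m\kappa(\eta)+\sum_{j<m}x_i^j\,\Omega_{i-1}\,.
\]
Order the exponents $a$ lexicographically, with $a_n$ the most significant coordinate. By the last display and induction on $n$,
\[
\kappa(x^a\eta)\ \in\ x^a\kappa(\eta)+\sum_{b<a}x^b\,\Omega_0\qquad\text{ for all }\eta\in\Omega_0\,.
\]
Let $a$ be the largest exponent with $w_a\neq0$. Then $\kappa^j(\omega)\in x^aw_a+\sum_{b<a}x^b\,\Omega_0$ for every $j$. Since $\Omega_n$ is the direct sum of the spaces $x^b\,\Omega_0$, this differential is nonzero.

The divisor $\dv\theta+E$ is thus defined and effective. By \eqref{eqn:genus} and~\eqref{eqn:delta}, its degree is
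\[
2g-2+\deg S+K-\ell^{n+1}+\deg\lfloor\Delta/Q\rfloor\ \le\ g-1+K+\left\lfloor\frac{nN}{\ell Q}\right\rfloor\ =\ N-d^*\,.
\]
If $P$ is a point outside $J$, then it does not occur in $E$, and by~\eqref{eqn:local} the entry $[t^{Q-1}]_Pf$ is the $Q$-th power of the value of $\theta/dt$ at $P$. If $P\in J$, then it occurs once in $E$, and $[t^{-1}]_Pf$ is the $Q$-th power of $\Res_P\theta$. In both cases the entry vanishes exactly when $P$ lies in the support of $\dv\theta+E$. Hence at most $N-d^*$ entries vanish.

\medskip

(2) Each row function has the form $f=(x_0-\gamma)^{-1}\prod_i\varphi_i(x_i)$, where $\varphi_i(x)$ is $x^{a_i}$ or $1+(x-\gamma_i)^{\ell-1}$. The required entry is the coefficient of $t^Q$ or of $t^0$ in the power series $tf$, so we may compute modulo $t^{Q+1}$. A product of series, or the inverse of a unit, then takes $O(Q^2)$ operations.

Given $x_{i-1}$, we obtain $\rho(x_{i-1})=\sum b_jt^j$ with $O(\log\ell)$ products and one inversion. The coefficients of $x_i=\sum z_jt^j$ are then
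\[
z_0=\xi b_0+\lambda_i\,,\qquad z_j=\begin{cases}b_j-z_{j/\ell}^\ell&\text{if $\ell$ divides $j\ge1$},\\ b_j&\text{if $\ell$ does not divide $j$}.\end{cases}
\]
Multiplying a running product by $\varphi_i(x_i)$ takes another $O(\log\ell)$ products. For a row of type~\eqref{eqn:second}, the constants $\gamma_i$ are generated one at a time from the label of its point. There are $n$ such steps, and only a bounded number of series is kept at any time. Membership in $J$ is a comparison of two labels.

\medskip

(3) Take $K=\lceil RN\rceil$, which is at least $N/(\ell-1)=\ell^{n+1}$. Then
\[
\frac{d^*}N\ >\ 1-R-\frac1{\ell-1}-\frac n{\ell Q}\,.
\]
When $d^*$ is positive, (1) shows that the rows of $\bG$ are independent. Let $Q$ be the least power of $p$ with $Q\ge n^2$, respectively with $Q\ge n/\varepsilon$; in the second case we may first shrink $\varepsilon$ so that $d^*>0$. Now apply (2), noting that $n=O(\log N)$. Converting integer indices to labels and exponents takes $O(n^2)$ further operations and $O(n)$ bits.
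\end{proof}

\begin{remark}
If $Q>nN/\ell$, then $\lfloor\Delta/Q\rfloor=0$, and no excess remains. We claim that the $K$ differentials $C^e(f\,dx_0)$, with $f$ as in \eqref{eqn:first} and~\eqref{eqn:second}, are then a basis of the space of all differentials with poles bounded by $S+J$.

They lie in this space and are independent, by the proof of~(1). By the Riemann--Roch theorem and~\eqref{eqn:genus}, the space has dimension $g-1+\deg S+\deg J=K$. One thus has a closed formula for a basis at every level of the tower, although for such large $Q$ the cost in (2) is no longer polylogarithmic.
\end{remark}

\begin{remark}
The codes keep the multiplicative property of algebraic geometry codes: a nonzero sum of coordinatewise products of $s$ codewords has at most $s(N-d^*)$ zero entries.

Indeed, let $B=\dv(dx_0)+E$, a divisor of degree at most $N-d^*$, and let $m_P$ be the multiplicity of the point $P$ in $B$. By the proof of~(1), each codeword has entries $(t^{m_P}u)(P)^Q$, where $u=\theta/dx_0$ lies in the Riemann--Roch space $L(B)$. A sum of $s$-fold products therefore has entries $(t^{sm_P}u)(P)^Q$ for some $u\in L(sB)$, and the assertion follows. For $\ell>2s+1$ and $K=\ell^{n+1}$, this gives strongly explicit, asymptotically good codes whose $s$-th powers also have relative distance bounded away from zero.
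\end{remark}

\begin{remark}
The field need not be fixed. Let $p=2$, and let $Q$ be the least power of $2$ with $Q\ge n$. By~(2), an entry takes $O(\log^3N)$ field operations, with an absolute constant. By~(1), one has $R+\delta\ge1-3/(\ell-1)$ whenever $d^*>0$; for dimensions below $\ell^{n+1}$, take $K=\ell^{n+1}$ and discard rows. This gives strongly explicit codes within $\varepsilon$ of the Singleton bound over alphabets of size $O(\varepsilon^{-2})$, even when $\varepsilon$ depends on $N$. The expander construction of Alon, Edmonds, and Luby~\cite{AEL} uses alphabets of size exponential in a power of $1/\varepsilon$.
\end{remark}

We turn to parity checks. Here the Frobenius map is used directly, as in~\cite{SS}: a word will be accepted if it comes from a function in an oversized space of polynomials, and $Q$-th powers will supply enough such words.

\begin{theorem}
\label{thm:check}
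Let $Q$ be a power of $p$, and let $1\le M<Q(\ell^2-\ell)$. Let $\bH$ be the matrix with entries
\[
[t^{Q-1}]_P\big(x_0^j\,x^a\big)\,,
\]
whose columns are indexed by the points $P$, and whose rows are indexed by the pairs $(j,a)$ with $0\le j<Q(\ell^2-\ell)-M$ and $a\in\{0,\dots,\ell-1\}^n$. Set $b=(M-1)\ell^n/Q$ and $\varepsilon=n/(\ell Q)$. Then the kernel of $\bH$ has dimension greater than
\[
b-\frac N{\ell-1}-\varepsilon N\,,
\]
and each of its nonzero elements has at least $N-b-\varepsilon N$ nonzero entries.
\end{theorem}

\begin{proof}
Let $\phi=\prod_{\alpha\in\Gamma}(x_0-\alpha)$. At a point $P$ one has $\phi^Q=t^Q\big(\phi'(\alpha_0)^Q+O(t^Q)\big)$. After multiplying the columns by nonzero constants, we may therefore assume that the entries of $\bH$ are the residues $\Res_P\big(x_0^jx^a\,dx_0/\phi^Q\big)$.

Let $\{y_a\}$ be the basis of $F_n$ dual to $\{x^a\}$ under the trace $\Tr$ to $F_0$. The minimal polynomial of $x_i$ over $F_{i-1}$ is $h(X-x_i)$, and has derivative $1$. By Euler's lemma, the basis dual to $1,x_i,\dots,x_i^{\ell-1}$ consists of the coefficients of
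\[
h(X-x_i)/(X-x_i)=(X-x_i)^{\ell-1}+1\,.
\]
By transitivity of the trace, each $y_a$ is a product of such coefficients, and hence a $k$-linear combination of the monomials $x^{a'}$. Set
\[
V=\{f\in F_n\mid\Tr(fx^a)\text{ is a polynomial in $x_0$ of degree $<M$ for each $a$}\}\,.
\]
Since $f=\sum_a\Tr(fx^a)\,y_a$, we have $V\subseteq L\big((M-1)(x_0)_\infty+\Delta\big)$.

We claim that $\bH c=0$ if and only if some $f\in V$ satisfies
\begin{equation}
\label{eqn:jets}
f\equiv c_P\pmod{t^Q}\qquad\text{ at every point }P\,.
\end{equation}
For any $c$, the approximation theorem gives $f\in F_n$ satisfying~\eqref{eqn:jets}. The functions $u_a=\Tr(fx^a)$ are regular on $\Gamma$. Changing them by multiples of $\phi^Q$ preserves~\eqref{eqn:jets}, so we may take them to be polynomials of degree less than $\deg\phi^Q=Q(\ell^2-\ell)$. For any such $f$, the entry of $\bH c$ in row $(j,a)$ is
\[
\sum_P\Res_P\frac{fx_0^jx^a\,dx_0}{\phi^Q}\ =\ \sum_{\alpha\in\Gamma}\Res_\alpha\frac{u_ax_0^j\,dx_0}{\phi^Q}\ =\ -\Res_\infty\frac{u_ax_0^j\,dx_0}{\phi^Q}\,.
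\]
This vanishes for all $0\le j<\deg\phi^Q-M$ exactly when $\deg u_a<M$, which proves the claim.

Let $c$ be a nonzero element of the kernel, with $f\in V$ as in~\eqref{eqn:jets}. Then $f\neq0$, and $f$ vanishes to order at least $Q$ wherever $c_P=0$. The number of such points is at most $\big((M-1)\ell^n+\deg\Delta\big)/Q=b+\varepsilon N$.

For the dimension, set $B=\big\lfloor\big((M-1)(x_0)_\infty-\Delta\big)/Q\big\rfloor$. If $u\in L(B)$, then $u^Qx^a$ lies in $L\big((M-1)(x_0)_\infty\big)$, so its trace is a polynomial of degree less than $M$. Thus $u^Q\in V$. Since $u^Q\equiv u(P)^Q\pmod{t^Q}$, the word $(u(P)^Q)_P$ lies in the kernel. Distinct $u$ give distinct words, because $\deg B\le b<N$. The rounding in $B$ affects only the places of $S$, so $\deg B>b-\varepsilon N-\deg S$. By Riemann's inequality and~\eqref{eqn:genus}, the kernel has dimension at least
\[
\deg B+1-g\ >\ b-\varepsilon N-\ell^{n+1}\,.\qedhere
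\]
\end{proof}

\begin{remark}
Fix $q$, and let $Q$ be the least power of $p$ with $Q\ge n^2$. As $M$ varies, $b/N$ runs through the interval $[0,1)$ in steps of size $o(1)$. The codes of Theorem~\ref{thm:check} therefore attain the Tsfasman--Vl\u adu\c t--Zink bound at every rate in $(0,1-1/(\ell-1))$. An entry of $\bH$ takes $O(\log^5N)$ operations, by the proof of Theorem~\ref{thm:main}\,(2). The matrix has at most $QN=O(N\log^2N)$ rows, which need not be independent.
\end{remark}

\section{Implementation and examples}

The procedure below spells out the proof of Theorem~\ref{thm:main}\,(2). Series are taken modulo $t^{Q+1}$, the coefficient of $t^j$ in \texttt{x} is written \texttt{x[j]}, and \texttt{L} stands for $\ell$.

\medskip\noindent\textbf{Input:} A row $(x_0-\gamma)^{-1}\prod_i\varphi_i(x_i)$, and the label $(\alpha_0,\lambda_1,\dots,\lambda_n)$ of a point~$P$.

\medskip\noindent\textbf{Output:} The entry of $\bG$ in this row and in column $P$.

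\medskip\noindent\textbf{Procedure:}

{\small
\begin{verbatim}
x := alpha_0 + t
if gamma = alpha_0 then y := 1 else y := t/(x - gamma)
for i from 1 to n do
     b := x^L/(x^(L-1) + 1)
     x[0] := xi*b[0] + lambda_i
     for j from 1 to Q do
          if L divides j then x[j] := b[j] - x[j/L]^L
          else x[j] := b[j]
     y := y*phi_i(x)
if P is in J then return y[0] else return y[Q]
\end{verbatim}
}

No divisor or differential is handled by the procedure. With the second choice of $Q$ in Theorem~\ref{thm:main}\,(3), it lets one compute any symbol of a codeword in one pass over the message, using $O(\log N)$ bits of memory.

\begin{example}
Let $\ell=2$ and $n=2$. The field is too small to give useful codes, but one can watch a pole being cancelled. The defining equations may be written
\[
x_1=x_1^2+\frac{x_0^2}{x_0+1}\,,\qquad x_2=x_2^2+\frac{x_1^3(x_0+1)}{x_0^2}\,.
\]
Using $C(dx_0)=0$ and $C(x_0\,dx_0)=dx_0$, one finds
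\[
C\Big(x_2\,\frac{dx_0}{x_0}\Big)=(u+x_1)\,\frac{dx_0}{x_0}\,,\qquad\text{ where }u=x_2+\frac{x_1^2}{x_0}\,.
\]
Consider a place at which $x_0=0$ and $x_1=1$. There $x_1+1$ vanishes to twice the order of $x_0$, and the identity
\[
u^2+u=x_1^2\Big(\frac{x_1+1}{x_0}+\frac1{x_0+1}\Big)
\]
shows that $u$ is regular and that the place is unramified over $F_0$. Hence $x_2$ has a simple pole, and $x_2\,dx_0/x_0$ has a double pole. Its image under $C$ has at most a simple pole, as~\eqref{eqn:divide} predicts.
\end{example}

\begin{example}
At relative distance $1/2$, the Gilbert--Varshamov bound gives the rate
\[
\frac12-\log_q\big(2\sqrt{1-1/q}\,\big)\,.
\]
For $\ell\ge7$ this is smaller than $1/2-1/(\ell-1)$, which lies in the range of rates allowed by Theorem~\ref{thm:main}. We thus have strongly explicit codes above the Gilbert--Varshamov bound for every square $q\ge49$.

Short series already suffice for this. The table lists the guaranteed rate
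\[
\frac12-\frac1{\ell-1}-\frac n{\ell Q}
\]
for $n=10$, rounded down. The last column is the Gilbert--Varshamov rate, rounded up.

\begin{table}[ht]
\caption{Guaranteed rate at relative distance $1/2$, for $n=10$}
\begin{center}
\begin{tabular}{|l|r|r|r|r|r|r|r|}
\hline
precision $Q$&8&16&32&64&128&256&GV\\
\hline
$q=64$&0.200&0.279&0.318&0.337&0.347&0.352&0.336\\
\hline
$q=256$&0.355&0.394&0.413&0.423&0.428&0.430&0.376\\
\hline
$q=1024$&0.428&0.448&0.457&0.462&0.465&0.466&0.401\\
\hline
\end{tabular}
\end{center}
\end{table}

For $q=256$ the length is $240\cdot2^{40}$. With $Q=16$ the code exceeds the Gilbert--Varshamov bound, and an entry of its generator matrix takes ten passes through the outer loop, on series with seventeen terms.
\end{example}

\noindent\textbf{Acknowledgment.} Besides the method of \cite{LP,SS}, the proofs borrow two familiar ideas. The triangular action of the Cartier operator on an Artin--Schreier extension is the mechanism behind the Deuring--Shafarevich formula; Booher and Cais~\cite{BC} compute with this operator in towers of such extensions. Couvreur~\cite{Couvreur} used its effect on poles in coding theory, for the different purpose of constructing codes over subfields.

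\begin{thebibliography}{99}

\bibitem{AEL}
N. Alon, J. Edmonds, and M. Luby, \emph{Linear time erasure codes with nearly optimal recovery}, Proc. 36th IEEE Symposium on Foundations of Computer Science, 1995, 512--519.

\bibitem{BC}
J. Booher and B. Cais, \emph{Iwasawa theory for $p$-torsion class group schemes in characteristic $p$}, arXiv:2107.12555.

\bibitem{CCMW}
Z. Chao, J. Cen, H. Ma, and H. Wang, \emph{Space-optimal algorithms for spanning forests in dynamic streams at every confidence level: with and without deletion constraints}, arXiv:2611.04365.

\bibitem{CDG}
G. Cohen, D. Doron, and N. Goldgraber, \emph{Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers}, arXiv:2609.32834.

\bibitem{CG}
J.-M. Couveignes and J. Gasnier, \emph{Explicit Riemann--Roch spaces in the Hilbert class field}, arXiv:2309.06754.

\bibitem{Couvreur}
A. Couvreur, \emph{Codes and the Cartier operator}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1983--1996.

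\bibitem{GS}
A. Garcia and H. Stichtenoth, \emph{On the asymptotic behaviour of some towers of function fields over finite fields}, J. Number Theory \textbf{61} (1996), 248--273.

\bibitem{GRSZ}
Z. Guo, R. Raj, C. Shangguan, and Z. Zhang, \emph{Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets}, arXiv:2604.13431.

\bibitem{LP}
D. A. Leonard and R. Pellikaan, \emph{Integral closures and weight functions over finite fields}, Finite Fields Appl. \textbf{9} (2003), 479--504.

\bibitem{NW}
A. K. Narayanan and M. Weidner, \emph{Subquadratic time encodable codes beating the Gilbert--Varshamov bound}, IEEE Trans. Inform. Theory \textbf{65} (2019), 6010--6021.

\bibitem{NOQ}
F. Noseda, G. Oliveira, and L. Quoos, \emph{Bases for Riemann--Roch spaces of one point divisors on an optimal tower of function fields}, arXiv:1106.6335.

\bibitem{Serre}
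J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

\bibitem{Shum}
K. W. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, and V. Deolalikar, \emph{A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound}, IEEE Trans. Inform. Theory \textbf{47} (2001), 2225--2241.

\bibitem{SS}
A. K. Singh and I. Swanson, \emph{An algorithm for computing the integral closure}, Algebra Number Theory \textbf{3} (2009), 587--595.

\bibitem{Stichtenoth}
H. Stichtenoth, \emph{Algebraic function fields and codes}, second edition, Graduate Texts in Mathematics \textbf{254}, Springer-Verlag, Berlin, 2009.

\bibitem{TVZ}
M. A. Tsfasman, S. G. Vl\u adu\c t, and Th. Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. \textbf{109} (1982), 21--28.

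\end{thebibliography}
\end{document}
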